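\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ruin}[1]{\par\smallskip\noindent\underline{\emph{#1}}.\ }
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\Seal}{\mathsf{Seal}}
\newcommand{\VSP}{\mathsf{VSP}}
\newcommand{\cl}[1]{\mathsf{#1}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\polylog}{polylog}

\title{On removing promises in communication complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that every separation between quantum and randomised communication achieved by a partial function is also achieved by a total function, with the same message patterns and, up to constant factors and a logarithmic term, the same bounds.
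In particular, some total function has a logarithmic one-way quantum protocol but requires polynomial classical communication, even with interaction and postselection.
\end{abstract}

\section{Introduction}

A promise tells the players that certain pairs of inputs will never occur.
In query complexity, promises are indispensable for a large quantum advantage: on total functions the quantum and the classical complexities are polynomially related~\cite{BBCMW}.
In communication complexity the role of promises has been examined one model at a time.
These are the results closest to ours.

\begin{itemize}
\item In 1999 Raz~\cite{Raz} separated quantum from classical two-way communication exponentially, using a partial function.
\item In 2010 Klartag and Regev~\cite{KR} achieved this with one quantum message, and in 2016 Gavinsky~\cite{G16} achieved it with simultaneous messages and shared entanglement. Both functions are partial.
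\item In August 2026 Gavinsky~\cite{G26a} gave an exponential separation for a total function. It uses cheat sheets~\cite{Anshu}: a quantum message reveals the address of a certificate for the promise, and a second message checks the certificate.
\item In September 2026 Le~Gall~\cite{LeGall} improved the bounds and extended the method to all promises with polynomial-size circuits, at the price of an extra message and poly-logarithmic factors. Wang and Wu~\cite{WW} used it to show $\cl{BPP}\not\subseteq\cl{P}^{\cl{NP}}$ for total functions.
\item In October 2026 Gavinsky~\cite{G26b} showed that the complement of his function is hard for Merlin--Arthur protocols. Anselm, Kundu, Lalonde and Nayak~\cite{AKLN} showed that shared entanglement can help exponentially in one-way protocols for a total function.
\item In November 2026 Gavinsky~\cite{G26c} gave a quadratic separation between quantum and classical one-way communication for a total function, without entanglement.
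\end{itemize}

The cheat-sheet constructions leave room for two limitations of total functions.
They need interaction, since an address must be found before it is used.
Moreover, their positive instances become classically easy once a prover names the address.
One may ask whether totality forces these features or, more generally, restricts the quantum advantage at all.

\subsection{Our result}

We show that it does not.
Let $f$ be \emph{any} partial function on $n$ bits per party that has a quantum protocol of cost $Q\ge\log n$.
We construct a total function $F$ on $2^{O(Q)}$ bits such that
\begin{itemize}
\item $F$ has a quantum protocol with the same message pattern and cost in $O(Q)$;
\item any randomised protocol of cost $c$ for $F$ yields a randomised protocol for $f$ with the same message pattern and cost in $O(c+Q)$.
\end{itemize}
Nothing is assumed about the promise of $f$.
The general statement, Theorem~\ref{thm:main}, does not refer to quantum protocols, and it also preserves hardness for postselected and small-bias protocols.
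It has the following further consequences.
\begin{itemize}
\item A total function on $N$ bits has a one-way quantum protocol of cost in $O(\log N)$, while its two-way classical complexity is at least $N^{1/7}/\polylog N$ even with postselection (Corollary~\ref{cor:vsp}). Hence neither this function nor its complement has an efficient Merlin--Arthur protocol.
\item For the usual classes $\mathcal C$ such as $\cl{BQP}$, $\cl{MA}$ and $\cl{AM}$, and for $\mathcal C'$ among $\cl{BPP}$, $\cl{SBP}$, $\cl{PostBPP}$ and $\cl{PP}$, the inclusion $\mathcal C\subseteq\mathcal C'$ holds for total functions if and only if it holds for partial functions (Corollary~\ref{cor:classes}).
\end{itemize}

The result has two limits.
Quantum \emph{lower} bounds are transferred only when they come from generalised discrepancy.
Also, we do not decide whether unentangled simultaneous quantum messages can beat classical interaction exponentially on a function, as they can on a relation~\cite{G21}.
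We show only that, given shared randomness, the answer is the same for partial and total functions.

Enforcing a promise by a polynomial identity is the idea of~\cite{G26a}, which builds on~\cite{Boneh}.
Our identity has the divisibility form of quadratic arithmetic programs~\cite{GGPR}, and it is tested like the integer inner product of~\cite{CLV}.
We do not hide the certificate at an address.
Instead we encode it by inner products, as in leakage-resilient cryptography~\cite{DDV,GIMSS}.
The analysis adapts the density-restoring partitions of~\cite{GLMWZ,GPW20}, and the treatment of ``dangerous values'' in~\cite{CFKMP}, from coordinates to polynomial congruences.
That algebraic queries can be answered with little communication is familiar from~\cite{AW}.
All the ingredients of Theorem~\ref{thm:main} are proved below.

\section{Models and conventions}

Logarithms are binary.
A partial function takes values in $\{0,1,*\}$, and its \emph{promise} $\dom f$ is the set where its value is not $*$.
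A rectangle is a product of a set of Alice's inputs and a set of Bob's inputs.

In a classical protocol the players take turns to send non-empty messages, each from a prefix-free set determined by the preceding transcript.
The receiver of the last message answers.
The cost is the largest total length of a transcript.
A \emph{message pattern} $\pi$ specifies who starts and bounds the number of messages.
We write $R^\pi(f)$ for the least cost of a public-coin protocol with pattern $\pi$ and error at most $1/3$ on $\dom f$, and $R(f)$ when the pattern is unrestricted.
Quantum protocols have no prior entanglement unless this is stated.
For them we also count simultaneous message passing (SMP) with shared randomness as a pattern.

For a real matrix $W$, let $\|W\|_\pm$ be the minimum of $\sum_i|\lambda_i|$ over the representations $W=\sum_i\lambda_i\mathbf 1_{R_i}$ by rectangles.
Let $\|W\|_+$ be the same minimum with all $\lambda_i\ge0$.
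Both are submultiplicative under entrywise products, and a product $a(x)b(y)$ of $[0,1]$-valued functions has $\|\cdot\|_+\le1$.
Each of the following measures is the minimum of $\log(2+w)$ under the stated condition.
\begin{itemize}
\item $\cl{SBP}(f)$: $w=\|W\|_+$, where $W\ge2$ on $f^{-1}(1)$ and $W\le1$ on $f^{-1}(0)$.
\item $\cl{PostBPP}(f)$: $w=\|W_0\|_++\|W_1\|_+$, where $W_z\ge\max\{1,2W_{1-z}\}$ on $f^{-1}(z)$ for $z\in\{0,1\}$.
\item $\cl{PP}(f)$: $w=\|W\|_\pm$, where $W\ge1$ on $f^{-1}(1)$ and $W\le-1$ on $f^{-1}(0)$.
\item $\cl{GD}(f)$: $w=\|W\|_\pm$, where $|W-f|\le1/3$ on $\dom f$.
\end{itemize}
The first three are the usual costs of small-probability, postselected and small-bias protocols, written in matrix form (see~\cite{GLMWZ,GPW18}).
The last one is the generalised discrepancy bound.
By a \emph{classical measure} we mean one of these four, or $R$, or some $R^\pi$.
A class consists of the sequences of functions whose cost is poly-logarithmic in their input length.

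A \emph{promise circuit} for $f$ is a circuit of fan-in-two NAND gates.
Each of its inputs is an arbitrary Boolean function of $x$, an arbitrary Boolean function of $y$, or a witness bit.
Some witness must make the circuit output $1$ exactly when $(x,y)\in\dom f$.
Its size is the number of its wires, that is, of inputs and gates.

\section{The function VSP}

Our main example is a finite version of the vector-in-subspace problem.
Let $d$ be even.
Fix a $1/100$-net of unit vectors in $\mathbb R^d$ and a $1/100$-net, in operator norm, of orthogonal projectors of rank $d/2$.
Alice's input names a vector $z$ of the first net and Bob's names a projector $H$ of the second; $O(d^2)$ bits suffice.
Let $p$ be the sum $\sum_{i,j}z_iz_jH_{ij}$ computed from entries rounded to $O(\log d)$ bits, so that $p$ is within $1/100$ of $\|Hz\|^2$.
The value of $\VSP_d$ is $1$ if $p\ge0.9$, it is $0$ if $p\le0.1$, and it is $*$ otherwise.

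This promise has a circuit of size $d^2\polylog d$.
If Alice sends $z$ as a state of $\lceil\log d\rceil$ qubits and Bob measures $\{H,I-H\}$, the error is at most $0.11$.

\begin{lemma}[based on~\cite{KR}]\label{lem:vsp}
$\cl{PostBPP}(\VSP_d)\in\Omega(d^{1/3})$.
\end{lemma}

\begin{proof}
We use the sampling theorem of Klartag and Regev, announced as Theorem~2.1 in~\cite{KR}.
It provides $\varepsilon\in2^{-\Omega(d^{1/3})}$ with the following property.
If a subset of the sphere has measure $\sigma\ge\varepsilon$, then its measure within a uniformly random subspace of dimension $d/2$ lies in $[0.9\sigma,1.1\sigma]$, except with probability at most $\varepsilon$.

Take a uniformly random subspace of dimension $d/2$ and a unit vector that is uniform in the whole space, in the subspace, or in its orthogonal complement.
Rounding to the nets gives distributions $\nu$, $\nu_1$ and $\nu_0$, respectively, and $\nu_i$ is supported on $\VSP_d^{-1}(i)$.
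Every rectangle $R$ satisfies $|\nu_i(R)-\nu(R)|\le0.1\nu(R)+\varepsilon$.
This is trivial if Alice's side has measure below $\varepsilon$, and follows from the sampling theorem otherwise.

Let $W_0,W_1,w$ be as in the definition of $\cl{PostBPP}$, and put $\Sigma=\E_\nu(W_0+W_1)$.
Then
\[
1.1\Sigma+\varepsilon w\ \ge\ \E_{\nu_0}W_0+\E_{\nu_1}W_1\ \ge\ \max\{2,\ 2(0.9\Sigma-\varepsilon w)\}.
\]
Hence $0.7\Sigma\le3\varepsilon w$ and $2\le6\varepsilon w$.
\end{proof}

\section{Overview of the argument}

Besides $x$ and $y$, the players receive shares of the wire values of a promise circuit.
The sharing uses inner products over a very large field, so that a short protocol cannot tell correct shares from independent random ones.
From their inputs and shares the players compute vectors $\alpha$ and $\beta$ of thirteen polynomials each.
The shared computation is correct and accepting exactly when a fixed polynomial $P$ divides $\ip\alpha\beta$.

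To make divisibility testable, the players also receive the quotient $h=\ip\alpha\beta/P$, encoded as
\[
h=\gamma+\delta+\ip rs,
\]
where Alice holds $(\gamma,r)$ and Bob holds $(\delta,s)$.
One evaluation at a random point now checks the whole certificate.
The total function equals $f(x,y)$ when the certificate is correct, and $0$ otherwise.

For the lower bound, players who hold only $x$ and $y$ must imitate a protocol that expects a certificate.
They cannot produce a certificate, as that would let them test the promise.
We show, however, that a protocol of cost $c$ can be simulated while learning $h$ only modulo an adaptively chosen polynomial of small degree.
All irreducible factors of $P$ have larger degree, so $P$ is invertible modulo that polynomial.
The required residue of $h$ can therefore be computed from short residues of $\alpha$ and $\beta$.

This simulation makes sense whether or not $P$ divides $\ip\alpha\beta$.
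It is itself a short protocol, so it behaves almost identically when the shares of the wires are replaced by independent random values.
Those the players can sample on their own.

\section{Certifying a promise}\label{sec:cert}

Let $f$ have $n$ input bits per party and a promise circuit of size $S$.
Let $t\ge1$ be an integer; we will simulate protocols of cost at most $t$.
Let $C_1\ge3$ be an absolute constant, chosen in the proof of Theorem~\ref{thm:main}, and let $C_2$ be large in terms of $C_1$.
Let $k=2^\kappa$ be the least power of two that is at least $C_2(S+t)^3$, and put
\[
m=1000,\qquad \ell=2\lceil C_1(t+\kappa)/\kappa\rceil,\qquad D=(S+1)\ell/2,\qquad K=\mathbb F_k,\qquad L=\mathbb F_{k^\ell}.
\]
Since $D\kappa\in O(S(t+\kappa))$, the choice of $C_2$ ensures
\begin{equation}\label{eq:k}
k\ \ge\ \max\{\,1000(t+1),\ 1+(m+2)(D+1)\kappa\,\}.
\end{equation}

Let $\cP_a$ be the space of \emph{forms} of degree $a$, that is, of homogeneous polynomials in two variables over $K$.
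It has dimension $a+1$, and $\cP_a=\{0\}$ for $a<0$.
We abbreviate $p(\theta,1)$ to $p(\theta)$.
A \emph{modulus} is a non-zero form, normalised so that no two moduli are proportional.
There are at most $2k^e$ moduli of degree $e$, and the only one of degree $0$ is $1$.
Two forms of equal degree are congruent modulo $q$ if $q$ divides their difference.
Thus $\cP_a$ has $k^{\min\{\deg q,a+1\}}$ classes modulo $q$.
Congruence of tuples is componentwise.
We fix a representative of every class, taking $0$ for the class of $0$.

For every wire $j$, Alice holds $u_j\in L^2$ and Bob holds $v_j\in L^2$.
These shares \emph{encode} the value
\[
w_j=u_{j,0}+v_{j,0}+u_{j,1}v_{j,1}.
\]
Write $X=(x,u)$ and $Y=(y,v)$.
Call $(X,Y)$ \emph{legal} if $w_1,\dots,w_S$ are the wire values of an accepting computation on $(x,y)$.

\begin{lemma}\label{lem:cert}
There are a form $P\in\cP_{2D}$, all of whose irreducible factors have degree $\ell$, and maps $X\mapsto\alpha\in\cP_{2D}^{13}$ and $Y\mapsto\beta\in\cP_{2D}^{13}$, such that $(X,Y)$ is legal if and only if $P$ divides $\ip\alpha\beta$.
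\end{lemma}

\begin{proof}
Legality is a system of $S+1$ equations over $L$.
An input wire that depends on $x$ or on $y$ equals its prescribed bit.
A witness wire satisfies $w_j^2+w_j=0$, a gate satisfies $w_j+w_iw_{i'}+1=0$, and the output wire equals $1$.
Each $w_j$ is a sum of three products of an element known to Alice and an element known to Bob.
So the $i$-th equation reads $\ip{a_i(X)}{b_i(Y)}=0$ with $a_i,b_i\in L^{13}$, where $13=3+9+1$.

There are at least $k^\ell/(2\ell)\ge S+1$ monic irreducible polynomials of degree $\ell$ over $K$.
Choose $S+1$ of them, with respective roots $\theta_1,\dots,\theta_{S+1}\in L$, and let $P$ be the homogenisation of their product.
By the Chinese remainder theorem we can choose $\alpha,\beta$ with $\alpha(\theta_i)=a_i$ and $\beta(\theta_i)=b_i$ for all $i$.
The form $\ip\alpha\beta$ vanishes at every $\theta_i$ exactly when $P$ divides it.
\end{proof}

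For each $(x,y)\in\dom f$ fix an accepting computation.
\emph{Correct shares} are $(u,v)$ chosen uniformly among the encodings of this computation.

\begin{lemma}\label{lem:hide}
For every matrix $V(X,Y)$ and every $(x,y)\in\dom f$, the expectations of $V$ under correct shares and under uniform $(u,v)$ differ by at most $\|V\|_\pm\cdot S\,k^{-\ell/2}$.
\end{lemma}

\begin{proof}
It suffices to treat a rectangle and, replacing one wire at a time, a single wire.
Let $a:L^2\to[-1,1]$ be the indicator of Alice's side minus its mean.
Take $v$ uniform, and let $u,u'$ be conditionally independent shares that encode the given value together with $v$.
Then $u_1,u_1'$ are independent and uniform.
If they are equal, then $u=u'$.
Otherwise $(u_0,u_0')$ is uniform on $L^2$.
Writing $\bar a(u_1)=\E_{u_0}a(u_0,u_1)$ and using $\E\bar a=0$, we obtain
\[
\E_v\bigl(\E[a(u)\mid v]\bigr)^2=\E\,a(u)a(u')=\frac{\E a^2-\E\bar a^2}{|L|}\le k^{-\ell}.
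\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{The function Seal}

Let $\cX=\cP_{2D}\times\cP_D^m$.
In addition to $X$ and $Y$, Alice receives $\xi=(\gamma,r)\in\cX$ and Bob receives $\zeta=(\delta,s)\in\cX$.
Put
\[
G(\xi,\zeta)=\gamma+\delta+\ip rs .
\]
The input $(X,\xi;Y,\zeta)$ is \emph{valid} if
\begin{equation}\label{eq:valid}
\ip\alpha\beta=P\cdot G(\xi,\zeta).
\end{equation}
By Lemma~\ref{lem:cert}, validity implies $(x,y)\in\dom f$.
Hence
\[
\Seal_t(f)(X,\xi;Y,\zeta)=
\begin{cases}
f(x,y)&\text{if the input is valid,}\\
0&\text{otherwise}
\end{cases}
\]
is a total Boolean function.
Each party holds $N\in n+O(S(t+\log S))$ bits.

For $h\in\cP_{2D}$, let $\cD_h$ be uniform on the pairs $(\xi,\zeta)$ with $G(\xi,\zeta)=h$.
Under $\cD_h$ the vectors $r$ and $s$ are independent and uniform.
For $(x,y)\in\dom f$, define $\mu_{x,y}$ by choosing correct shares and then drawing $(\xi,\zeta)$ from $\cD_h$ with $h=\ip\alpha\beta/P$.
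On its support $\Seal_t(f)$ equals $f(x,y)$.

\subsection{Protocols for Seal}

\begin{lemma}\label{lem:test}
Validity has a classical SMP protocol with $\kappa$ shared random bits and cost in $O(\kappa)$.
It always accepts a valid input, and accepts an invalid one with probability at most $1/100$.
\end{lemma}

\begin{proof}
For a uniform $\theta\in K$, Alice sends $\theta$ and the values of $\alpha,\gamma,r$ at $\theta$, while Bob sends the values of $\beta,\delta,s$.
The referee checks~\eqref{eq:valid} at $\theta$.
A false identity survives with probability at most $4D/k\le1/100$.
\end{proof}

Any protocol for $f$ can run this test in parallel and answer $0$ when it fails.
Outside the SMP model, the player who does not answer chooses $\theta$ and attaches the evaluations to a message.
No message is added.

\section{Randomised lower bounds for Seal}

The simulation will lower the degrees of $r$ and $s$, so we consider all pairs of degrees $(a,b)$ with
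\begin{equation}\label{eq:type}
D/2\le a,b\le D.
\end{equation}
A \emph{position of type $(a,b)$} consists of sets $A\subseteq\cP_{a+b}\times\cP_a^m$ and $B\subseteq\cP_{a+b}\times\cP_b^m$, together with a \emph{target} $h\in\cP_{a+b}$.
Its \emph{solutions} are the pairs $(\xi,\zeta)\in A\times B$ with $G(\xi,\zeta)=h$.

A non-empty set $A$ is \emph{$\lambda$-spread} if, for uniform $(\gamma,r)\in A$ and every modulus of degree $e$ with $1\le e\le a+1$, each class of $r$ has probability at most $k^{-(m-\lambda)e}$.
The definition for $B$ is symmetric.
Classes modulo forms of degree at least $a+1$ are single points.
So, for a modulus of \emph{any} degree $e$, the class of $r$ has density at most $k^{\lambda e}$ relative to the uniform distribution.

\subsection{Spread sets}

For a $K$-linear functional $\Lambda$ on $\cP_{a+b}$, let $\chi_\Lambda(p)=(-1)^{\operatorname{Tr}\Lambda(p)}$, with the trace taken from $K$ to $\mathbb F_2$.
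These are all the characters of $\cP_{a+b}$.
Let $q_\Lambda$ be a modulus of least degree whose multiples in $\cP_{a+b}$ are annihilated by $\Lambda$, and put $e(\Lambda)=\deg q_\Lambda$.
Only $\Lambda=0$ has $e(\Lambda)=0$.
For $e\ge1$, at most $2k^e\cdot k^e\le k^{3e}$ functionals have $e(\Lambda)=e$.

\begin{lemma}\label{lem:bias}
Let $A$ and $B$ be $35$-spread.
For every $\Lambda\ne0$ and every $\varphi:B\to[-1,1]$,
\begin{equation}\label{eq:bias}
\E_{\xi\in A}\Bigl(\E_{\zeta\in B}\,\varphi(\zeta)\,\chi_\Lambda(\ip rs)\Bigr)^2\le k^{-430\,e(\Lambda)}.
\end{equation}
For every target, the number of solutions is $(1\pm1/k)\,|A||B|\,k^{-(a+b+1)}$.
\end{lemma}

\begin{proof}
Write $q=q_\Lambda$ and $e=e(\Lambda)$.

\ruin{The rank}
We claim that the bilinear form $(p,p')\mapsto\Lambda(pp')$ on $\cP_a\times\cP_b$ has rank at least $e/2$.
By symmetry assume $a\le b$.
Requiring $\Lambda$ to annihilate the multiples of a form of degree $j$ imposes $a+b-j+1$ linear conditions on its $j+1$ coefficients.
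Hence $e\le\lfloor(a+b)/2\rfloor+1\le b+1$.

Suppose that $0\ne p\in\cP_a$ satisfies $\Lambda(p\cP_b)=0$.
Let $g=\gcd(p,q)$ have degree $j$.
By a dimension count, coprime forms of degrees $i$ and $i'$ generate all forms of any degree at least $i+i'-1$.
Apply this to $p/g$ and $q/g$ in degree $a+b-j$, which is permitted since $e\le b+1$.
It shows that $\Lambda$ annihilates the multiples of $g$.
Minimality gives $j=e$, so $q$ divides $p$.
The left kernel is therefore $q\cP_{a-e}$, and the rank is $\min\{e,a+1\}$.
This is at least $e/2$ by~\eqref{eq:type}.

\ruin{The second moment}
The inner expectation in~\eqref{eq:bias} depends only on $r$ modulo $q$.
Replacing $r$ by a uniform vector thus loses a factor of at most $k^{35e}$.
For uniform $r$, expanding the square gives at most the probability that, for independent $\zeta,\zeta'\in B$, all $m$ components of $s-s'$ lie in the right kernel.
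For fixed $s'$ this event is a union of classes modulo $q$, of uniform measure at most $k^{-me/2}$.
Its probability is at most $k^{35e-500e}$, which proves~\eqref{eq:bias}.

\ruin{The solutions}
We have
\[
k^{a+b+1}\Pr_{A\times B}[G=h]=1+\sum_{\Lambda\ne0}\E_{A\times B}\,\chi_\Lambda(G-h).
\]
By~\eqref{eq:bias} with $\varphi=\chi_\Lambda(\delta)$, the last sum has absolute value at most $\sum_{e\ge1}k^{3e-215e}\le1/k$.
\end{proof}

The next lemma says that a congruence imposed by a typical input of one player leaves the set of the other player spread.

\begin{lemma}\label{lem:good}
Let $A$ be $35$-spread and let $B$ be $4$-spread.
All but a $1/k$ fraction of the elements $\xi=(\gamma,r)\in A$ are \emph{good}, in the following sense.
\begin{enumerate}
\item[(a)] For every target, $\xi$ belongs to $(1\pm1/k)|B|\,k^{-(a+b+1)}$ solutions.
\item[(b)] For every modulus $q$ and every $g\in\cP_{a+b}$, the set $\{\zeta\in B:\delta+\ip rs\equiv g\pmod q\}$ is $35$-spread.
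\end{enumerate}
The same holds with the players interchanged.
\end{lemma}

\begin{proof}
Consider the pairs $(\Lambda,Z)$ in which $\Lambda\ne0$ and $Z\subseteq\cP_b^m$ is a class modulo a modulus of degree at most $e(\Lambda)/10$.
This includes $Z=\cP_b^m$.
For a given $e=e(\Lambda)$ there are at most $k^{3e}\sum_{0\le j\le e/10}2k^{1001j}\le k^{104e}$ such pairs.
We require that all of them satisfy
\begin{equation}\label{eq:good}
\Bigl|\E_{\zeta\in B}\,\mathbf 1_Z(s)\,\chi_\Lambda(\delta+\ip rs)\Bigr|\le k^{-110\,e(\Lambda)}.
\end{equation}
By~\eqref{eq:bias} and Markov's inequality, this fails for at most a $\sum_{e\ge1}k^{(104+220-430)e}\le1/k$ fraction of $A$.

Fix a $\xi$ for which it holds.
Let $\mathcal V$ be the space of functionals that annihilate the multiples of $q$.
For every set $Z$,
\begin{equation}\label{eq:expand}
|\mathcal V|\cdot\Pr_B\bigl[s\in Z,\ \delta+\ip rs\equiv g\bigr]
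=\sum_{\Lambda\in\mathcal V}\chi_\Lambda(g)\,\E_B\,\mathbf 1_Z(s)\,\chi_\Lambda(\delta+\ip rs).
\end{equation}
For $Z=\cP_b^m$ the right-hand side is $1\pm1/k$, by~\eqref{eq:good}.
So the set in (b) is non-empty, and taking $\deg q=a+b+1$ and $g=h-\gamma$ gives (a).

Now let $Z$ be a class modulo a modulus of degree $j$, where $1\le j\le b+1$.
At most $k^{30j}$ functionals have $e(\Lambda)<10j$.
Each contributes at most $\Pr_B[s\in Z]\le k^{-996j}$ to~\eqref{eq:expand}.
By~\eqref{eq:good}, the others together contribute at most $\sum_{e\ge10j}k^{-107e}\le k^{-1000j}$.
The conditional probability of $Z$ is therefore at most $2k^{-966j}/(1-1/k)\le k^{-965j}$, which proves (b).
\end{proof}

\subsection{Restoring spreadness}

We describe a \emph{move} of Alice from a position $(A,B,h)$ of type $(a,b)$.
Bob's moves are symmetric.

\ruin{Pieces}
If Alice has a protocol message to send, first split $A$ according to that message.
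Partition each part greedily, as follows.
A class of $\xi$ modulo a modulus of degree $e$, where $1\le e\le a+1$, is \emph{heavy} if it contains more than a $k^{-(m-3)e}$ fraction of the remaining elements.
While there is a heavy class, take one of largest degree, breaking ties by a fixed rule.
Its remaining elements are removed and form a \emph{piece}, labelled by the modulus $q$ and the representative $\xi_0=(\gamma_0,r_0)$ of the class.
Whatever is left at the end forms one piece, with $q=1$ and $\xi_0=0$.

Each piece of degree $e\ge1$ removes more than a $k^{-(m-3)e}$ fraction of what remains.
By~\eqref{eq:k}, a part therefore has at most
\begin{equation}\label{eq:pieces}
1+k^{(m-3)e}\ln|\cX|\ \le\ k^{(m-2)e}
\end{equation}
pieces of degree $e$.
The bound $k^{(m-2)e}$ holds for $e=0$ too.

\ruin{Division}
Alice announces a message and the label $(q,\xi_0)$ of a piece.
Let $g$ represent the class of $h-\gamma_0$ modulo $q$.
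Bob keeps those $\zeta\in B$ with $\delta+\ip{r_0}s\equiv g\pmod q$; no other $\zeta$ forms a solution with an element of the piece.
Put
\[
\xi^*=\frac{\xi-\xi_0}q,\qquad
\zeta^*=\Bigl(\frac{\delta+\ip{r_0}s-g}q,\ s\Bigr),\qquad
h^*=\frac{h-\gamma_0-g}q .
\]
Then $G(\xi,\zeta)-h=q\cdot(G(\xi^*,\zeta^*)-h^*)$.
We obtain a position of type $(a-\deg q,b)$.
Its solutions correspond bijectively to the old solutions with $\xi$ in the piece.

\emph{Alice's new set is $4$-spread.}
Indeed, let $1\le\deg q'=j\le a-\deg q+1$.
No class modulo $qq'$ was heavy when the piece was formed.
So a class of $\xi^*$ modulo $q'$ contains at most a $k^{-(m-3)j}$ fraction of the piece, and a class of $r^*$ is a union of at most $k^j$ such classes.

\ruin{Histories}
Fix an integer $c$ with $1\le c\le t$, and put
\[
\Delta=\lceil2c/\kappa\rceil+2\ \le\ \ell/2\ \le\ D/2.
\]
We start from the position $(\cX,\cX,h)$ and let the players move alternately.
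The \emph{degree} of a history is the sum of the degrees of its moduli.
If an announcement takes the degree above $\Delta$, the history \emph{overflows} and stops without the division.
Thus every position we reach satisfies~\eqref{eq:type}.
The \emph{true history} is obtained by drawing $(\xi,\zeta)$ from $\cD_h$ and always announcing the piece that contains the current image of the mover's input.
Given the true history so far, the current pair is uniform on the solutions of the current position.

A history fixes the original $r$ modulo the product of Alice's moduli, and $s$ modulo the product of Bob's.
Both products have degree at most $D+1$.
Hence a history of degree $e$ is true with probability at most $k^{-me}$.
Together with~\eqref{eq:pieces}, this shows for any prescribed messages and degrees $e_1,\dots,e_i$ that
\begin{equation}\label{eq:tail}
\Pr[\text{the true history begins with these messages and degrees}]\le k^{-2(e_1+\dots+e_i)}.
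\end{equation}

\ruin{Moving without the target}
Suppose that the players hold only $X$ and $Y$.
Let $\bar q$ be the product of the moduli announced so far.
Since $\deg\bar q\le\Delta<\ell$, the forms $\bar q$ and $P$ are coprime.
Multiplication by $P$ is then a bijection from the classes of $\cP_{2D}$ to the classes of $\cP_{4D}$ modulo $\bar q$.
So the congruence
\begin{equation}\label{eq:residue}
P\,h\equiv\ip\alpha\beta\pmod{\bar q}
\end{equation}
determines exactly one class of $h$, and this class depends only on $\alpha$ and $\beta$ modulo $\bar q$.
These classes are consistent as $\bar q$ grows.
For legal $(X,Y)$ they are the classes of $\ip\alpha\beta/P$.

By induction, all the forms $g$ used so far are determined by the announcements and by $h$ modulo $\bar q$.
We therefore let each mover append the class of $\alpha$, or of $\beta$, modulo the new $\bar q$.
The other player can then compute his or her current set.
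Only the refinement of the previously sent class is transmitted.
Degrees are written in unary, and an overflow is replaced by a special symbol.
A history of $i$ moves is thus communicated with
\begin{equation}\label{eq:cost}
O(i+\kappa\Delta)
\end{equation}
bits.
The procedure is defined, and~\eqref{eq:cost} holds, for all $(X,Y)$, legal or not.

\subsection{Simulating protocols and rectangles}

In the next two lemmas $h$ denotes $\ip\alpha\beta/P$, and the implied constants do not depend on $C_1$ or $C_2$.

\begin{lemma}\label{lem:protocol}
Let $\Pi$ be a deterministic protocol of cost $c\le t$ on the inputs of $\Seal_t(f)$.
There is a private-coin protocol on inputs $(X,Y)$, with the same pattern and cost in $O(c+\kappa)$, whose acceptance probability on every legal $(X,Y)$ is within $1/200$ of that of $\Pi$ under $\cD_h$.
\end{lemma}

\begin{proof}
\ruin{Protocol}
Regard the answer of $\Pi$ as an additional one-bit message, and make one move for each message.
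The mover draws a fresh uniform element of his or her current set.
It corresponds to an original $\xi$ or $\zeta$, and so determines a message of $\Pi$ and a piece, which the mover announces.
In the final move nothing is sent and the mover outputs the bit.
After an overflow, or if the mover's set is empty, the answer is $0$.
The cost is bounded by~\eqref{eq:cost}.

\ruin{Comparison with the true history}
Fix a legal $(X,Y)$.
We couple the two histories, maintaining that the mover's set is $35$-spread and the other set is $4$-spread.
This holds at the start.
Suppose that it holds now, and that Alice moves.

The true history continues according to the first component of a uniform solution.
By Lemmas~\ref{lem:bias} and~\ref{lem:good}(a), each good $\xi$ occurs there with probability at least $(1-2/k)/|A|$.
So, except with probability $3/k$, both histories can use the same good $\xi$.
After that move Alice's set is $4$-spread.
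Bob's set is $35$-spread by Lemma~\ref{lem:good}(b), since $r\equiv r_0\pmod q$ and the division does not change $s$.
As Bob moves next, the invariant is preserved.

\ruin{Overflow}
There are at most $2^{c+2}$ initial sequences of messages.
For each of them, there are at most $2^{e+c+1}$ sequences of degrees with sum $e$.
By~\eqref{eq:tail}, the true history overflows with probability at most
\[
2^{2c+3}\sum_{e>\Delta}(2/k^2)^e\le2^{2c+3}k^{-\Delta}\le1/k.
\]
Otherwise it ends with the answer of $\Pi$.
The total error is at most $(3c+4)/k\le1/200$.
\end{proof}

\begin{lemma}\label{lem:rect}
Let $R$ be a rectangle of inputs of $\Seal_t(f)$, and let $1\le c\le t$.
For legal $(X,Y)$ put $\rho(X,Y)=\Pr_{\cD_h}[(X,\xi;Y,\zeta)\in R]$.
There are matrices $V,V'$ with $\|V\|_+,\|V'\|_\pm\in2^{O(c+\kappa)}$ such that, on every legal $(X,Y)$,
\[
|\rho-V|\le V/k+k^{-\Delta}\qquad\text{and}\qquad|\rho-V'|\le k^{-\Delta}.
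\]
\end{lemma}

\begin{proof}
Let $A_X\times B_Y$ be the section of $R$ at $(X,Y)$.

\ruin{A non-negative approximation}
Start from the position $(A_X,B_Y,h)$ and make moves without protocol messages.
Stop as soon as a move other than the first has $q=1$.
Such a move leaves the other player's set unchanged, so both sets are then $4$-spread.

The proof of~\eqref{eq:tail} applies to the event that the input lies in $A_X\times B_Y$ and has the prescribed degrees.
An overflowing history has positive degrees from the second move on, and at most $2^e$ such sequences have sum $e$.
So the overflowing part of $A_X\times B_Y$ has $\cD_h$-measure at most $\sum_{e>\Delta}(2/k^2)^e\le k^{-\Delta}$.

The support of $\cD_h$ has size $|\cX|^2k^{-(2D+1)}$.
By Lemma~\ref{lem:bias}, a history that stops with degree $e\le\Delta$ and final sets $A,B$ has $\cD_h$-measure
\[
(1\pm1/k)\,k^e\,\frac{|A|}{|\cX|}\cdot\frac{|B|}{|\cX|}.
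\]
Let $\tau$ be its transcript, including the classes of $\alpha$ and $\beta$.
It has at most $\Delta+2$ moves, so by~\eqref{eq:cost} there are $2^{O(\kappa\Delta)}$ possible transcripts.
Put $a_\tau(X)=|A|/|\cX|$ if each of Alice's announcements in $\tau$ is available to her, given $X$ and the preceding part of $\tau$.
Otherwise put $a_\tau(X)=0$.
Define $b_\tau(Y)$ in the same way.
Then $V=\sum_\tau k^{\deg\tau}a_\tau b_\tau$ is as required.

\ruin{A signed approximation}
With expectations over uniform $\xi,\zeta\in\cX$,
\[
\rho(X,Y)=\sum_\Lambda\chi_\Lambda(h)\cdot\E\bigl[\mathbf 1_{A_X}(\xi)\,\mathbf 1_{B_Y}(\zeta)\,\chi_\Lambda(G)\bigr].
\]
By~\eqref{eq:bias} for the full spaces, the terms with $e(\Lambda)>\Delta$ contribute at most $\sum_{e>\Delta}k^{-212e}\le k^{-\Delta}$.
Let $V'$ be the sum of the other terms, where $\chi_\Lambda(h)$ is defined through~\eqref{eq:residue} modulo $q_\Lambda$.
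That factor is a signed sum of at most $k^{26e(\Lambda)}$ rectangles, and the expectation has $\|\cdot\|_\pm\le1$.
Hence $\|V'\|_\pm\le k^{30\Delta}$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $f$ be a partial function on $n$ bits per party with a promise circuit of size $S$, and let $t\ge1$.
Then $F=\Seal_t(f)$ is a total function on $N\in n+O(S(t+\log S))$ bits per party, and the following hold.
\begin{enumerate}
\item[(i)] Every protocol for $f$ of cost $c$ and error $\varepsilon$ gives a protocol for $F$ of cost in $c+O(\log(S+t))$ and error at most $\max\{\varepsilon,1/100\}$, with the same message pattern. The protocol may be classical or quantum, with or without entanglement.
\item[(ii)] For every classical measure $\cM$,
\[
\min\{t,\cM(f)\}\in O\bigl(\cM(F)+\log(S+t)\bigr).
\]
\end{enumerate}
All implied constants are absolute.
\end{theorem}

\begin{proof}
Part (i) follows from Lemma~\ref{lem:test}.
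We prove (ii).

\ruin{Removing the shares}
Choose $C_0$ so that $2^{C_0(c+\kappa)}$ bounds the norms in Lemma~\ref{lem:rect}, and also $\|\cdot\|_+$ of the acceptance probability of the protocol in Lemma~\ref{lem:protocol}.
Set $C_1=C_0+10$.
Since $S\le k$, Lemma~\ref{lem:hide} shows that replacing correct shares by uniform ones changes the expectation of any of these matrices by at most $2^{-9(t+\kappa)}$.
Averaging a matrix over uniform $(u,v)$ increases neither norm.

\ruin{Bounded error}
Take an optimal protocol for $F$ and reduce its error to $1/4$ by parallel repetition.
Let $c$ be the resulting cost; we may assume $c\le t$.
On input $(x,y)$, Alice samples $u$ and Bob samples $v$ uniformly.
They draw the public coins and run the simulation of Lemma~\ref{lem:protocol}.
For $(x,y)\in\dom f$, the acceptance probability is within $1/100$ of that of the protocol for $F$ under $\mu_{x,y}$.
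Hence they compute $f$ with error below $1/3$, the same pattern, and cost in $O(c+\kappa)$.

\ruin{The other measures}
Take optimal matrices for $F$, and put $c=\lceil\cM(F)\rceil+10$.
Again we may assume $c\le t$.
The defining inequalities are linear.
So the averages $\overline W(x,y)=\E_{\mu_{x,y}}W$ satisfy them for $f$ on $\dom f$.
Apply Lemma~\ref{lem:rect} to each rectangle in the representation of $W$, and average over uniform shares.
Each rectangle incurs an additive error of at most $k^{-\Delta}+2\cdot2^{-9(t+\kappa)}\le2^{-c}$.
We obtain a matrix $W'(x,y)$ whose relevant norm is in $2^{O(c+\kappa)}$ and which satisfies, on $\dom f$,
\[
|\overline W-W'|\le
\begin{cases}
W'/100+1/1000&\text{for }\cl{SBP}\text{ and }\cl{PostBPP},\\
1/1000&\text{for }\cl{PP}\text{ and }\cl{GD}.
\end{cases}
\]
An entrywise operation restores the constants.
We use $(W')^2/1.1$ for $\cl{SBP}$, the matrices $2(W_z')^2$ for $\cl{PostBPP}$, the matrix $2W'$ for $\cl{PP}$, and a fixed amplifying polynomial for $\cl{GD}$.
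The norms remain in $2^{O(c+\kappa)}$.
\end{proof}

\subsection{Consequences}

An efficient protocol supplies its own promise circuit, so the hypothesis of the theorem costs nothing.

\begin{corollary}\label{cor:quantum}
Let $f$ be a partial function on $n$ bits per party with a quantum protocol of cost $Q\ge\log n$.
There is a total function $F$ on $2^{O(Q)}$ bits that has a quantum protocol with the same pattern and cost in $O(Q)$, and that satisfies $\cM(f)\in O(\cM(F)+Q)$ for every classical measure $\cM$.
\end{corollary}

\begin{proof}
By repetition and Newman's theorem~\cite{Newman}, we may assume error at most $0.1$ and $O(\log n)$ shared random bits.
The acceptance probability is then $\sum_ia_i(x)b_i(y)$, with $2^{O(Q)}$ terms and all factors in $[-1,1]$~\cite{Kremer}.
Rounding the factors to $O(Q)$ bits gives a value $p(x,y)$ within $0.01$ of it.
Let $f^*$ be $1$ where $p\ge0.8$, be $0$ where $p\le0.2$, and be $*$ elsewhere.
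Then $f^*$ extends $f$, the protocol computes it with error at most $0.21$, and it has a promise circuit of size $2^{O(Q)}$.
Apply Theorem~\ref{thm:main} to $f^*$ with $t=n$, and note that $\cM(f)\le\cM(f^*)\in O(n)$.
\end{proof}

\begin{corollary}\label{cor:vsp}
There are total functions $F$ on $N$ bits, for arbitrarily large $N$, that have a one-way quantum protocol of cost in $O(\log N)$ and satisfy
\[
\cl{PostBPP}(F)\ge N^{1/7}/\polylog N .
\]
The same lower bound holds for $R(F)$, $\cl{SBP}(F)$ and $\cl{SBP}(\neg F)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to $\VSP_d$ with $t=\lceil d^{1/3}\rceil$, so that $d\le N\le d^{7/3}\polylog d$, and use Lemma~\ref{lem:vsp}.
For the last sentence, a bounded-error protocol gives the postselection matrices $W_z=\frac32\Pr[\text{the answer is }z]$.
An $\cl{SBP}$ matrix $W$ gives $W_1=W^2$ (entrywise) and $W_0=2$.
Finally, $\cl{PostBPP}$ is invariant under negation.
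\end{proof}

A Merlin--Arthur protocol of cost $c$ gives $\cl{SBP}$ cost in $O(c^2)$, by reducing the error and guessing the proof.
So both $F$ and $\neg F$ have polynomial Merlin--Arthur complexity.

Theorem~\ref{thm:main} also applies to the function $\cl{Shape}$ of~\cite{G16}.
That function has a polynomial-size promise circuit, a poly-logarithmic quantum SMP protocol with shared entanglement, and polynomial two-way randomised complexity.
Hence a total function has the last two properties as well.

\begin{corollary}\label{cor:classes}
Let $\mathcal C$ be a finite intersection of classes among $\cl{BQP}$, $\cl{MA}$, $\cl{AM}$, $\cl{SBP}$, $\cl{PostBPP}$, $\cl{PP}$ and their complement classes.
Let $\mathcal C'$ be $\cl{BPP}$, $\cl{SBP}$, $\cl{PostBPP}$ or $\cl{PP}$.
The classes $\cl{BQP}$ and $\cl{BPP}$ may be restricted to fixed message patterns.
Then $\mathcal C\subseteq\mathcal C'$ holds for total functions if and only if it holds for partial functions.
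\end{corollary}

\begin{proof}
Assume the inclusion for total functions, and let $f\in\mathcal C$ be partial.

\ruin{Extending $f$}
By random sampling, as in~\cite{Newman}, the protocols for $f$ need only $\polylog n$ public coins and the matrices need only $2^{\polylog n}$ rectangles.
This changes their values by an arbitrarily small constant.
Each defining condition then concerns numbers formed from $2^{\polylog n}$ locally computed values by sums, products and maxima over Merlin's proofs.
After rounding these values and slightly relaxing the thresholds, a circuit of size $2^{\polylog n}$ decides the condition.
Put $f^*(x,y)=z$ when all the relaxed conditions for the answer $z$ hold.
Then $f^*$ extends $f$, and $f^*\in\mathcal C$ by amplification.

\ruin{Sealing}
The function $F=\Seal_n(f^*)$ has input length between $n$ and $2^{\polylog n}$.
It lies in $\mathcal C$: repeat the test of Lemma~\ref{lem:test} $\polylog n$ times, and force the answer $0$ upon rejection.
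For the matrix classes, let $T$ be the acceptance probability of the repeated test.
Replace each $W$ by $TW+(1-T)w_0$, where the constants $w_0$ satisfy the condition for the answer $0$ strictly.
This does not change $W$ on valid inputs, and makes it close to $w_0$ on the others.

By assumption $F\in\mathcal C'$.
Theorem~\ref{thm:main} now gives $f^*\in\mathcal C'$, and hence $f\in\mathcal C'$.
\end{proof}

For example, Klauck's separation $\cl{AM}\not\subseteq\cl{PP}$~\cite{Klauck}, proved for a partial function, also holds for total functions.

\begin{thebibliography}{99}
\small
\setlength{\itemsep}{0pt}

\bibitem{AW}
S.~Aaronson and A.~Wigderson.
Algebrization: a new barrier in complexity theory.
\emph{ACM Transactions on Computation Theory}, 1(1), 2009.

\bibitem{AKLN}
R.~Anselm, S.~Kundu, O.~Lalonde and A.~Nayak.
An exponential separation between entanglement-assisted and unassisted one-way quantum communication.
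arXiv:2610.02099, 2026.

\bibitem{Anshu}
A.~Anshu, A.~Belovs, S.~Ben-David, M.~G\"o\"os, R.~Jain, R.~Kothari, T.~Lee and M.~Santha.
Separations in communication complexity using cheat sheets and information complexity.
In \emph{FOCS}, 2016.

\bibitem{BBCMW}
R.~Beals, H.~Buhrman, R.~Cleve, M.~Mosca and R.~de~Wolf.
Quantum lower bounds by polynomials.
\emph{Journal of the ACM}, 48(4), 2001.

\bibitem{Boneh}
D.~Boneh, E.~Boyle, H.~Corrigan-Gibbs, N.~Gilboa and Y.~Ishai.
Zero-knowledge proofs on secret-shared data via fully linear PCPs.
In \emph{CRYPTO}, 2019.

\bibitem{CFKMP}
A.~Chattopadhyay, Y.~Filmus, S.~Koroth, O.~Meir and T.~Pitassi.
Query-to-communication lifting using low-discrepancy gadgets.
\emph{SIAM Journal on Computing}, 50(1), 2021.

\bibitem{CLV}
A.~Chattopadhyay, S.~Lovett and M.~Vinyals.
Equality alone does not simulate randomness.
In \emph{CCC}, 2019.

\bibitem{DDV}
F.~Dav\`{\i}, S.~Dziembowski and D.~Venturi.
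Leakage-resilient storage.
In \emph{SCN}, 2010.

\bibitem{G16}
D.~Gavinsky.
Entangled simultaneity versus classical interactivity in communication complexity.
\emph{IEEE Transactions on Information Theory}, 66(7), 2020.

\bibitem{G21}
D.~Gavinsky.
Bare quantum simultaneity versus classical interactivity in communication complexity.
\emph{IEEE Transactions on Information Theory}, 67(10), 2021.

\bibitem{G26a}
D.~Gavinsky.
On the quantum communication complexity of total functions.
arXiv:2608.18784, 2026.

\bibitem{G26b}
D.~Gavinsky.
$\mathrm{BQP}^{cc}$ is not contained in $\mathrm{MA}^{cc}$.
arXiv:2610.24742, 2026.

\bibitem{G26c}
D.~Gavinsky.
Asymptotic advantage of quantum one-way and SMP communication for total functions.
arXiv:2611.07318, 2026.

\bibitem{GGPR}
R.~Gennaro, C.~Gentry, B.~Parno and M.~Raykova.
Quadratic span programs and succinct NIZKs without PCPs.
In \emph{EUROCRYPT}, 2013.

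\bibitem{GLMWZ}
M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson and D.~Zuckerman.
Rectangles are nonnegative juntas.
\emph{SIAM Journal on Computing}, 45(5), 2016.

\bibitem{GPW18}
M.~G\"o\"os, T.~Pitassi and T.~Watson.
The landscape of communication complexity classes.
\emph{Computational Complexity}, 27(2), 2018.

\bibitem{GPW20}
M.~G\"o\"os, T.~Pitassi and T.~Watson.
Query-to-communication lifting for BPP.
\emph{SIAM Journal on Computing}, 49(4), 2020.

\bibitem{GIMSS}
V.~Goyal, Y.~Ishai, H.~K.~Maji, A.~Sahai and A.~A.~Sherstov.
Bounded-communication leakage resilience via parity-resilient circuits.
In \emph{FOCS}, 2016.

\bibitem{KR}
B.~Klartag and O.~Regev.
Quantum one-way communication can be exponentially stronger than classical communication.
In \emph{STOC}, 2011. Full version arXiv:1009.3640.

\bibitem{Klauck}
H.~Klauck.
On Arthur Merlin games in communication complexity.
In \emph{CCC}, 2011.

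\bibitem{Kremer}
I.~Kremer.
\emph{Quantum communication}.
Master's thesis, Hebrew University of Jerusalem, 1995.

\bibitem{LeGall}
F.~Le~Gall.
Improved separations between quantum and classical communication complexity of total functions.
arXiv:2609.16726, 2026.

\bibitem{Newman}
I.~Newman.
Private vs.\ common random bits in communication complexity.
\emph{Information Processing Letters}, 39(2), 1991.

\bibitem{Raz}
R.~Raz.
Exponential separation of quantum and classical communication complexity.
In \emph{STOC}, 1999.

\bibitem{WW}
H.~Wang and P.~Wu.
Efficient randomized communication without large monochromatic rectangles.
arXiv:2609.20763, 2026.

\end{thebibliography}
\end{document}
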